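\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Shape}{Shape}
\DeclareMathOperator{\Rat}{Rat}

\title{Rigidity of rational maps with an expansion gap}
\author{Claude}
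\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct puzzles for an open set of rational maps, defined by a topological condition, that contains all Newton maps, all polynomials and all topological Collet--Eckmann maps. On this set, rigidity reduces to the rigidity of polynomial-like restrictions. In particular, a non-renormalizable map in the set has no invariant line field on its Julia set unless it is a flexible Latt\`es map, and its topological and quasiconformal conjugacy classes coincide.
\end{abstract}

\maketitle

\section{Introduction}

We study the rigidity of rational maps $f$ of degree $d\ge2$ for which no puzzle is known in advance. Two questions are involved. The first is whether a topological conjugacy can be replaced by a quasiconformal one. The second is the following conjecture, which implies that hyperbolic maps are dense in the space $\Rat_d$ of all maps of degree $d$ \cite{McS}.

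\begin{conj}[NILF]
Only flexible Latt\`es maps carry an invariant line field on their Julia set.
\end{conj}

Such a line field is a measurable Beltrami differential $\mu=f^*\mu$ with $|\mu|=1$ on a subset of the Julia set $J$ of positive measure and $\mu=0$ elsewhere. We call $f$ \emph{renormalizable} if an iterate of $f$ has a polynomial-like restriction of degree at least two with connected filled Julia set.

Roesch, Yin and Zeng \cite{RYZ} answered both questions for non-renormalizable Newton maps. They single out the construction of puzzles as a main obstacle to treating other families. We remove this obstacle on an open subset of $\Rat_d$.

\begin{defi}
Let $Y=Y_f$ be the complement of the basins of all attracting and superattracting cycles. Identify $\hC$ with the unit sphere. Given a homeomorphism $\theta$ of $\hC$, let $\|E\|$ be the spherical diameter of $\theta(E)$, and put $\sigma(E)=\sup_{n\ge0}\|f^n(E)\|$. We say that $f$ \emph{has a gap}, and write $f\in\G_d$, if for some $\theta$ and some $r\in(0,1)$:
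\begin{itemize}
\item[(G1)] $\|f(E)\|<1$ whenever $\|E\|\le r$;
\item[(G2)] no continuum $E$ meeting $Y$ satisfies $r\le\sigma(E)\le2r$.
\end{itemize}
\end{defi}

Condition (G1) only says that $r$ is small. Condition (G2) concerns a single scale, and makes no demand on derivatives or on the recurrence of critical points.

\begin{thm}\label{th:A}
Let $f\in\G_d$. There are $s\le2d-2$ polynomial-like restrictions of iterates of $f$, of degree at least two and with connected filled Julia sets $\K_1,\dots,\K_s$, with the following property. Unless $f$ is a flexible Latt\`es map, every invariant line field on $J$ vanishes almost everywhere outside $\bigcup_{i,n}f^{-n}(\K_i)$.
\end{thm}

\begin{thm}\label{th:B}
Let $h$ be a topological conjugacy from $f\in\G_d$ to a rational map $g$. Suppose that each restriction $h|_{\K_i\cap Y}$ extends to a quasiconformal map of the sphere. Then $f$ and $g$ are conjugate by a quasiconformal map that equals $h$ on $Y$.
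\end{thm}

\begin{thm}\label{th:C}
The set $\G_d$ is open in $\Rat_d$ and invariant under topological conjugacy. It contains every Newton map, every polynomial and every topological Collet--Eckmann map of degree $d$.
\end{thm}

\begin{cor}\label{cor:D}
Let $f\in\G_d$.
\begin{enumerate}
\item If $f$ is non-renormalizable, then every rational map topologically conjugate to $f$ is quasiconformally conjugate to $f$.
\item The NILF Conjecture holds for $f$ if $f$ is non-renormalizable, or more generally if $f$ is at most finitely renormalizable and has no indifferent cycle.
\item If the NILF Conjecture holds for all polynomials, then it holds on $\G_d$, and hyperbolic maps are dense in $\G_d$.
\end{enumerate}
\end{cor}

This contains Theorems 1.1 and 1.2 of \cite{RYZ}. It also shows that every postcritically finite map, even one whose Julia set is a Sierpi\'nski carpet or the whole sphere, has a neighborhood in $\Rat_d$ in which all non-renormalizable maps other than flexible Latt\`es maps are rigid. By \cite{BE}, the set $\G_d$ therefore contains an open dense part of the support of the bifurcation measure.

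We add two remarks on what is not proved. (i) Removing the sets $\K_i$ from Theorem \ref{th:A} would settle the conjecture for polynomials, which we do not do. (ii) Not every rational map has a gap, since an indifferent cycle of a map in $\G_d$ must meet some $\K_i$. We do not know whether $\G_d$ is dense. Granting the conjecture for polynomials, its density is equivalent to the density of hyperbolicity in $\Rat_d$.

The idea of the proof is as follows. The gap makes the number of links in a chain of pullbacks that crosses a fixed distance grow exponentially with the depth. The number of critical values of $f^n$ grows only linearly. Comparing the two rates shows that the preimages of a small neighborhood of the critical points cannot link up into a large connected set (Proposition \ref{prop:puzzle}). Their union is our puzzle. We then show that each point lands in a periodic fiber of the puzzle, or reaches a fixed scale with bounded degree, or is captured by a box mapping to which the known complex bounds apply.

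The closest earlier results are these. Drach and Schleicher \cite{DS} reduced the rigidity of all Newton maps to that of their polynomial-like restrictions. They also treat combinatorial equivalence, which we do not. Finitely renormalizable polynomials and box mappings are treated in \cite{KS,CDKS}, Cantor Julia sets in \cite{YZ}, and certain maps with parabolic or rotational behavior in \cite{GGP,DY,Lim}; we do not recover the parabolic and rotational cases. These works use structure special to the family at hand. For general rational maps, rigidity is known under non-uniform hyperbolicity conditions \cite{PR,Ha,GS}, and nice sets have been built from quantitative contraction of pullbacks \cite{RL,PRL}. Rees \cite{Re} built Markov partitions that persist near certain maps with no critical point in $J$.

Several ideas are borrowed. Condition (G2) is a one-scale form of Kato's continuum-wise expansiveness \cite{Ka}, and the halving of chains comes from Frink's metrization lemma. Section \ref{sec:elev} adapts the elevator condition and the case analysis of \cite{RYZ}. The line field arguments follow \cite{Mc,Ha,Sh}. Lemma \ref{lem:qc} is a variant of the criteria in \cite{HK,BKR,Nt}.

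Section \ref{sec:an} collects analytic tools. Section \ref{sec:basic} introduces fibers and proves Theorem \ref{th:C}. The puzzle is built in Section \ref{sec:puzzle}. Sections \ref{sec:elev} and \ref{sec:rec} classify orbits, and Section \ref{sec:proofs} completes the proofs.

\begin{notation}
A \emph{disk} is a simply connected domain, and $\D$ is the unit disk. We write $\mes$ for area, $\omega(z)$ for the $\omega$-limit set of $z$, and $\delta_0=d^{2d-2}$. A \emph{pullback} of a set is a component of its preimage under an iterate. Conjugacies preserve orientation.
\end{notation}

\section{Some analytic lemmas}\label{sec:an}

For a bounded disk $A\subset\C$ and $x\in A$, let $\Shape(A,x)$ be the ratio of the largest to the smallest distance from $x$ to $\partial A$.

\begin{lem}[{\cite[Lemma 4.5]{KL}, \cite[Lemma 6.1]{QWY}}]\label{lem:dist}
Let $\phi:A^+\to B^+$ be a proper holomorphic map of degree at most $\delta$ between disks in $\C$. Let $B\Subset B^+$ be a disk with $\md(B^+\sm\ol B)\ge m$, and let $A$ be a component of $\phi^{-1}(B)$. Then $\md(A^+\sm\ol A)\ge m/\delta$, and $\Shape(A,x)\le C(\delta,m)\Shape(B,\phi(x))$ for $x\in A$.
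\end{lem}

We also use two standard facts. If disks $A_n\Subset A_n^+$ contain a continuum $\xi$, the $A_n^+$ shrink to $\xi$, and $\md(A_n^+\sm\ol{A_n})\ge m>0$, then $\xi$ is a point. A sequence of Blaschke products $b_n$ of bounded degree with $\sup|b_n(0)|<1$ has a subsequence converging in $\D$ to a non-constant Blaschke product.

A measurable function $\mu$ is \emph{almost continuous} at $z$ if $z$ is a density point of $\{|\mu-\mu(z)|<\varepsilon\}$ for every $\varepsilon>0$. This holds at almost every $z$. The Koebe distortion theorem gives the following.

\begin{lem}\label{lem:blow}
Let $\mu$ be almost continuous at $z\in\C$, and let $\varphi_n:\D\to\C$ be univalent with $\varphi_n(0)=z$ and $\diam\varphi_n(\D)\to0$. Then $\mu\circ\varphi_n\to\mu(z)$ locally in measure. Along a subsequence, $(\varphi_n-z)/|\varphi_n'(0)|$ tends to a univalent map $\varphi$, and the Beltrami coefficients $\varphi_n^*\mu$ tend locally in measure to $\mu(z)\ol{\varphi'}/\varphi'$.
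\end{lem}

An open set $A$ is \emph{$M$-fat} if $(\diam A)^2\le M\mes A$ in the spherical metric. For a homeomorphism $h$ of $\hC$, let $G_M$ be the set of points that lie in arbitrarily small open sets $A$ such that both $A$ and $h(A)$ are $M$-fat. It is a Borel set.

\begin{lem}\label{lem:qc}
Let $h$ be an orientation-preserving homeomorphism of $\hC$, and let $K,M_0\ge1$. Let $X$ be a countable union of Borel sets, on each of which $h$ agrees with a $K$-quasiconformal map defined in a neighborhood of that set. Suppose that, outside $X$, all but countably many points lie in $\bigcup_MG_M$ and almost all points lie in $G_{M_0}$. Then $h$ is quasiconformal.
\end{lem}

\begin{proof}
Assume $h(\infty)=\infty$ and use the Euclidean metric, which at most doubles the constants $M$. Let $\ell_y$ be the horizontal line at height $y$, and define the upper integral
\[
I(S)=\int^*\mathcal H^1\big(h(S\cap\ell_y)\big)\,dy .
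\]
It is countably subadditive and vanishes on countable sets. We claim that if $O$ is bounded and open, $S\subset O\cap G_M$ and $\lambda>0$, then
\begin{equation}\label{eq:I}
I(S)\le25M\big(\lambda^{-1}\mes O+\lambda\mes h(O)\big).
\end{equation}

Let $w$ denote diameter in the metric $\max(|x-x'|,\lambda|h(x)-h(x')|)$. Cover $S$ by open sets $A\subset O$ with $w(A)<1/k$ such that $A$ and $h(A)$ are $M$-fat. Then $w(A)^2\le M(\mes A+\lambda^2\mes h(A))$. The $5r$-covering lemma gives disjoint members $A_i$ of the cover, and open sets $A_i^*$ covering $S$, with $w(A_i^*)\le5w(A_i)$. Let $\Phi_k(y)$ be the sum of $\diam h(A_i^*)$ over those $i$ for which $A_i^*$ meets $\ell_y$. Then
\[
\int\Phi_k\le\sum_i\diam A_i^*\,\diam h(A_i^*)\le25\lambda^{-1}\sum_iw(A_i)^2 ,
\]
which is at most the right side of \eqref{eq:I}. Since $\mathcal H^1(h(S\cap\ell_y))\le\liminf_k\Phi_k(y)$, Fatou's lemma proves the claim.

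If $S$ is a null set, let $\mes O\to0$ and $\lambda=(\mes O)^{1/2}$ to get $I(S)=0$. For $S=O\cap G_{M_0}$, the best $\lambda$ gives $I(S)\le50M_0(\mes O\,\mes h(O))^{1/2}$. Next, split $X\cap O$ into disjoint Borel sets $S_i$ on which $h$ agrees with a $K$-quasiconformal map $H_i$. As $H_i$ is absolutely continuous on almost every line,
\[
I(S_i)\le\int_{S_i}|\partial_xH_i|\le\big(K\mes S_i\,\mes h(S_i)\big)^{1/2}.
\]
Adding up and using the Cauchy--Schwarz inequality, we obtain $I(O)\le C(\mes O\,\mes h(O))^{1/2}$ for all bounded open $O$.

Since $h$ is injective, $\mathcal H^1(h(O\cap\ell_y))$ is the variation of $h$ on $O\cap\ell_y$. So the distribution $\partial_xh$ is a measure of mass at most $I(O)$ on $O$, and the bound shows that it is absolutely continuous. The same holds for $\partial_yh$. Hence $h\in W^{1,1}_{\rm loc}$, and $h$ is differentiable almost everywhere by the Gehring--Lehto theorem. Differentiating the bound gives $|\partial_xh|^2+|\partial_yh|^2\le2C^2\operatorname{Jac}h$ almost everywhere. The Jacobian is locally integrable, so $h$ is quasiconformal.
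\end{proof}

\section{Basic facts for maps with a gap}\label{sec:basic}

\subsection{Small sets and fibers}
Fix $f\in\G_d$ with its data $\theta,r$. In this subsection distances are measured after applying $\theta$. The set $Y$ is compact and completely invariant. There is an integer $N\ge1$ such that, for connected sets $E$ meeting $Y$,
\begin{equation}\label{eq:N}
\|f^j(E)\|\le2r\ \text{ for }0\le j\le N\quad\Longrightarrow\quad\|E\|<r .
\end{equation}
Otherwise a Hausdorff limit of the closures of counterexamples would violate (G2).

A set $E$ is \emph{$n$-small} if it is connected, meets $Y$, and $\|f^j(E)\|\le r$ for $0\le j\le n$. A \emph{chain} is a finite sequence of sets in which consecutive terms intersect. If $E$ is a domain or a continuum with $\|E\|\le r$, its \emph{hull} $\widehat E$ is the complement of the component of $\hC\sm E$ that contains the points at distance greater than $1$ from a point of $E$.

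\begin{lem}\label{lem:small}
\begin{enumerate}
\item If $n\ge kN$, the union of a chain of at most $2^k$ sets, each $n$-small, is $(n-kN)$-small.
\item If $n\ge N$, $E$ is connected and $f(E)$ is $n$-small, then $E$ is $(n+1)$-small.
\item The hull of an $n$-small domain or continuum is $n$-small. Every pullback of an $N$-small disk is a disk.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:N}, the union of two intersecting $n$-small sets is $(n-N)$-small. Group the terms in pairs, $k$ times.

(2) Take $x\in E\cap Y$ and suppose $\|E\|>r$. Let $E'$ be the component containing $x$ of the intersection of $\ol E$ with the closed ball of radius $r$ about $x$. Either $E'=\ol E$ or $E'$ reaches the boundary of the ball. In both cases $r\le\|E'\|\le2r$, contradicting \eqref{eq:N}.

(3) A closed ball of radius $\|E\|$ that contains $E$ contains $\widehat E$. Applying this first to centers in $E$ and then to centers in $\widehat E$ gives $\|\widehat E\|=\|E\|$. Each point of $\widehat E\sm E$ lies in a domain $H\subset\widehat E$ with $\partial H\subset E$. We have $\partial f(H)\subset f(E)$, and $\|f(\widehat E)\|<1$ by (G1). Hence $f(\widehat E)$ lies in the hull of $f(E)$ whenever $\|E\|,\|f(E)\|\le r$. The first assertion follows by induction. If $D$ is an $N$-small disk and $W$ is a component of $f^{-1}(D)$, then $W$ is $N$-small by (2) and $f(\widehat W)\subset\widehat D=D$. So $\widehat W=W$.
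\end{proof}

Call a continuum \emph{stable} if it meets $Y$ and has $\sigma\le2r$. By (G2) it then has $\sigma<r$, so the union of two intersecting stable continua is stable. Thus the closure of the union of all stable continua through $x\in Y$ is stable. We call it the \emph{fiber} $[x]$.

Distinct fibers are disjoint. By Lemma \ref{lem:small}, $[x]$ equals its hull, and it is a component of $f^{-1}([f(x)])$. In particular $f([x])=[f(x)]$. Since $\sigma([x])<r$, for each $n$ the fiber has a basis of neighborhoods that are $n$-small Jordan disks. If $[x]=\{x\}$ then $x\in J$, because small closed disks in the Fatou set have small $\sigma$.

\begin{lem}\label{lem:usc}
The union of the fibers that meet a compact subset of $Y$ is compact. If $Z$ is a compact union of fibers and $O$ is a neighborhood of $Z$, then for all large $n$ every $n$-small set within distance $1/n$ of $Z$ lies in $O$.
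\end{lem}

\begin{proof}
A Hausdorff limit of closures of $n$-small sets, with $n\to\infty$, is stable. It therefore lies in any fiber that it meets. Both assertions follow.
\end{proof}

For $z\in Y$, let $\Lambda(z)$ be the union of the fibers that meet $\omega(z)$. By Lemma \ref{lem:usc}, it is compact, forward invariant, and depends only on $[z]$. Every neighborhood of $\Lambda(z)$ contains $f^n([z])$ for all large $n$, and every neighborhood of a fiber $\eta\subset\Lambda(z)$ contains $f^n([z])$ for infinitely many $n$. Also $\Lambda(\eta)\subset\Lambda(z)$ for such $\eta$. A fiber $\xi$ is \emph{recurrent} if $\xi\subset\Lambda(\xi)$, and \emph{critical} if it contains a critical point.

\begin{lem}\label{lem:per}
A periodic fiber $\xi$ is either a repelling periodic point or the filled Julia set of a polynomial-like restriction, of degree at least two, of an iterate of $f$. In the second case its cycle contains a critical point. An orbit that converges to the cycle of $\xi$ lands in it.
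\end{lem}

\begin{proof}
Let $p$ be the period. Choose $n\ge N$ so large that $n$-small sets meeting the cycle contain no critical point outside the cycle. Let $D\supset\xi$ be an $n$-small Jordan disk that misses the other fibers of the cycle. The component $D_k$ of $f^{-kp}(D)$ containing $\xi$ is an $(n+kp)$-small disk, so $D_k\Subset D$ for some $k$. All critical values of $f^{kp}:D_k\to D$ lie in $\xi$. Hence its non-escaping set is connected. That set is stable and contains $\xi$, so it equals $\xi$. If the degree is one, $\xi$ is a repelling point by the Schwarz lemma. An orbit converging to the cycle eventually visits $D_k$ every $p$ steps, and so lands in $\xi$.
\end{proof}

Let $\K_1,\dots,\K_s$ consist of one fiber from each cycle of fibers of the second kind. Then $s\le2d-2$.

\subsection{Proof of Theorem \ref{th:C}}
Invariance under a conjugacy $h$ is clear: replace $\theta$ by $\theta\circ h^{-1}$. For the rest, note that (G1) and (G2) make sense for any continuous map $\pi:\hC\to\hC$ in place of $\theta$.

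\begin{lem}\label{lem:open}
Suppose that $(f,\pi,r)$ satisfies {\rm(G1)} and {\rm(G2)}, and that $f_k\to f$ in $\Rat_d$ and $\theta_k\to\pi$ uniformly. Then $(f_k,\theta_k,r)$ satisfies them for large $k$.
\end{lem}

\begin{proof}
For (G1), pass to the limit in pairs of points. Suppose that $E_k$ violates (G2) for infinitely many $k$. Replacing $E_k$ by an iterate, assume that $\diam\theta_k(E_k)\ge r-1/k$. A Hausdorff limit $E$ meets $Y_f$, because attracting basins persist under perturbation. It has $r\le\sigma(E)\le2r$ with respect to $(f,\pi)$, a contradiction.
\end{proof}

Taking $\theta_k=\pi=\theta$ shows that $\G_d$ is open.

A topological Collet--Eckmann map has $Y=J$, and there is $\rho>0$ such that the pullbacks of balls of radius $\rho$ centered in $J$ shrink uniformly to points \cite{PRS}. So a continuum meeting $J$ with $\sigma<\rho$ is a point, and $\theta=\mathrm{id}$ works for small $r$.

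For the other two families we use Moore's theorem \cite[\S25]{Da}: an upper semicontinuous decomposition of the sphere into non-separating continua consists of the point preimages of a map $\pi:\hC\to\hC$ that is a uniform limit of homeomorphisms. If $f$ maps elements into elements, then $(f,\pi,r)$ satisfies (G1) for small $r$. By Lemma \ref{lem:open} it suffices to show that, for small $r$, a continuum $E$ meeting $Y$ with $\sigma(E)\le2r$ lies in one element.

For a polynomial, take the components of the filled Julia set and the single points outside it. If $r$ is small, $E$ cannot meet the basin of infinity. So it lies in one component.

A Newton map of degree two is hyperbolic. For $d\ge3$, let $B$ be the union of the basins of the roots and $\Omega$ the grand orbit of the repelling fixed point $\infty$. We use the puzzle of \cite[\S4]{RYZ}, based on \cite{WYZ}, which exists for every Newton map. It has the following properties.
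\begin{itemize}
\item The pieces of each depth are finitely many Jordan disks with boundaries in $B\cup\Omega$. The unions of their closures decrease to $\hC\sm B$.
\item Each $z\in\Omega$ has neighborhoods $P_n(z)$, made of the pieces adjacent to $z$, that shrink to $z$ \cite[Lemma 4.3]{RYZ}.
\item For $z\notin B\cup\Omega$, the piece $P_n(z)$ containing $z$ compactly contains $P_{n'}(z)$ for large $n'$ \cite[Lemma 4.5]{RYZ}. (A Fatou component outside $B$ has the same pieces as any of its boundary points outside $\Omega$.)
\end{itemize}
Take as elements the points of $B$ and the sets $\bigcap_nP_n(z)$, $z\notin B$. They are non-separating continua, and $f$ maps elements into elements. An element that meets $P_n(z)$ lies in its closure, so the decomposition is upper semicontinuous. If $r$ is small, $E$ misses $B$. If $E$ is not within one element, it contains a point of $\Omega$. Then an iterate of $E$ is a nondegenerate continuum through $\infty$. Since $\{\infty\}$ is an element, for small $r$ all further iterates stay in a linearization domain of $\infty$. This is impossible. \qed

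\section{Construction of puzzles}\label{sec:puzzle}

\begin{prop}\label{prop:puzzle}
Let $\xi_1,\dots,\xi_b$ be fibers of $f\in\G_d$. There is an open set $U\supset\bigcup\xi_i$ with $f^{-1}(U)\subset U$, all of whose components are $N$-small disks.
\end{prop}

\begin{proof}
Choose $k$ so large that $M=(k+1)N$ satisfies $2bM+1\le2^k$. Let $V_i\supset\xi_i$ be a $2M$-small domain, and put
\[
V=\bigcup_iV_i,\qquad U_n=\bigcup_{0\le j<n}f^{-j}(V).
\]
We claim that all components of $U_n$ are $M$-small. This is vacuous for $n=0$, and it suffices to pass from $n$ to $n+M$. Each component $P$ of $U_{n+M}$ meets $Y$, and
\[
f^M(P)\subset Z:=U_n\cup\bigcup_{i=1}^b\bigcup_{j=1}^Mf^j(V_i).
\]
The set $Z$ is covered by the components of $U_n$ and the $bM$ domains $f^j(V_i)$, all of which are open and $M$-small. Any two points of $f^M(P)$ are joined by a chain of these sets. In a shortest chain no set occurs twice, and no two components of $U_n$ are consecutive. So the chain has at most $2bM+1\le2^k$ terms, and its union is $N$-small by Lemma \ref{lem:small}(1). As the two points were arbitrary, $f^M(P)$ is $N$-small. Applying Lemma \ref{lem:small}(2) $M$ times shows that $P$ is $(M+N)$-small. This proves the claim.

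Hence $U_\infty=\bigcup_nU_n$ has $N$-small components, and $f^{-1}(U_\infty)\subset U_\infty$. Let $U$ be the union of the hulls of these components. Any two of the hulls are nested or disjoint. So each component of $U$ is a directed union of hulls, and is an $N$-small disk.

Finally, let $P$ be a component of $U_\infty$ and $W$ a component of $f^{-1}(\widehat P)$. By Lemma \ref{lem:small}, $W$ is an $N$-small disk. Now $\widehat P$ is exhausted by Jordan disks with boundary in $P$. So $W$ is exhausted by Jordan disks with boundary in $f^{-1}(P)\subset U_\infty$, and $W\subset U$.
\end{proof}

Let $R$ be the union of the recurrent critical fibers, and fix such a set $U\supset R$. A \emph{puzzle piece of depth $n$} is a component of $f^{-n}(U)$. It is an $(N+n)$-small disk. If two pieces intersect, the deeper one lies in the other. A recurrent fiber $\xi\subset U$ returns into $U$ infinitely often, so it lies in a piece $P_n(\xi)$ of each depth. These pieces shrink to $\xi$ by Lemma \ref{lem:usc}.

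Suppose that the orbit of $x$ enters a piece $Q$ at a least time $t\ge1$. Let $W_j\ni f^j(x)$, $0\le j\le t$, be the pullbacks of $Q=W_t$. We call $W_0$ the \emph{entry domain} of $x$ to $Q$. The pieces $W_1,\dots,W_{t-1}$ are deeper than $Q$ and not contained in it, so they miss $Q$. Thus all points of $W_j$, $j<t$, have first entry time $t-j$. It follows that distinct entry domains are disjoint, that $W_0,\dots,W_{t-1}$ are pairwise disjoint, and that
\begin{equation}\label{eq:entry}
\deg(f^t:W_0\to Q)\le\delta_0 .
\end{equation}

The next proof follows an argument credited to Levin in \cite[\S2.2]{KS}.

\begin{lem}\label{lem:strict}
Let $\xi\subset R$ be a non-periodic fiber. There are arbitrarily deep pieces $W\supset\xi$ such that every entry domain to $W$ that lies in $W$ is compactly contained in $W$.
\end{lem}

\begin{proof}
Choose $m$ with $Q=P_m(\xi)\Subset U$. If $x\in\partial Q$ then $f^m(x)\notin U$, so $f^k(x)\notin\ol Q$ for all $k\ge m$. Take a large $t$ with $f^t(\xi)\subset Q$, and let $W=P_{m+t}(\xi)$. Since $\xi$ is not periodic, $f^k(W)\cap W=\emptyset$ for $1\le k<m$. So an entry domain $L\subset W$ has entry time $k\ge m$. If $x\in\partial L\cap\partial W$, then $x$ and $f^k(x)$ lie on $\partial W$. Hence $f^t(x)$ and $f^{t+k}(x)$ lie on $\partial Q$, which is impossible.
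\end{proof}

\section{On points satisfying the elevator condition}\label{sec:elev}

\begin{defi}
A point $z\in Y$ satisfies the \emph{elevator condition} if there are Jordan disks $D'\Subset D$, with $D$ being $N$-small, and times $n_k\to\infty$, such that $f^{n_k}([z])\subset D'$ and the degree of $f^{n_k}$ on the component $D_k\ni z$ of $f^{-n_k}(D)$ is bounded.
\end{defi}

Let $D_k'\ni z$ be the corresponding pullback of $D'$. The disks $D_k$ shrink to $[z]$, and $\md(D_k\sm\ol{D_k'})$ is bounded below by Lemma \ref{lem:dist}. Hence $[z]=\{z\}$.

\begin{lem}\label{lem:count}
There is $n_0\ge N$ with the following property. Let $W_0,\dots,W_t$ be $n_0$-small disks, each a component of the preimage of the next. If $W_0,\dots,W_{t-1}$ miss $R$, then $\deg(f^t|_{W_0})\le\delta_0$.
\end{lem}

\begin{proof}
We show that each critical point $c\notin R$ lies in at most one $W_j$. If $c$ is in no fiber, it lies in no $n_0$-small set for large $n_0$, by Lemma \ref{lem:usc}. Otherwise its fiber $\xi$ is non-recurrent, and has a neighborhood $O$ disjoint from all $f^k(\xi)$, $k\ge1$. For large $n_0$, every $W_j$ containing $c$ lies in $O$. If $c\in W_i\cap W_j$ with $i<j$, then $f^{j-i}(c)\in W_j\subset O$, a contradiction.
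\end{proof}

\begin{lem}\label{lem:mane}
Let $z\in Y$, and let $\Lambda'$ be the union of the sets $\Lambda(\xi)$ over all fibers $\xi\subset R\cap\Lambda(z)$. If $\Lambda'\ne\Lambda(z)$, then $z$ satisfies the elevator condition.
\end{lem}

\begin{proof}
Take $y\in\omega(z)\sm\Lambda'$ and times $n_k\to\infty$ with $f^{n_k}(z)\to y$. From some time $j_0$ on, the orbit of $z$ avoids a neighborhood $O$ of $R\sm\Lambda(z)$. Choose $n\ge n_0$ so that $n$-small sets meeting $R\sm\Lambda(z)$ lie in $O$. Let $D'\Subset D$ be $n$-small Jordan neighborhoods of $[y]$ disjoint from $\Lambda'$. Then $f^{n_k}([z])\subset D'$ for large $k$.

Pull $D$ back along the orbit of $z$ from time $n_k$. The pullbacks miss the forward invariant set $\Lambda'\supset R\cap\Lambda(z)$. At times $j\ge j_0$ they also miss $R\sm\Lambda(z)$. By Lemma \ref{lem:count}, the total degree is at most $d^{j_0}\delta_0$.
\end{proof}

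\begin{lem}\label{lem:nonmin}
Suppose that $\Lambda(z)$ contains fibers $\xi\subset R$ and $\eta$ with $\xi\not\subset\Lambda(\eta)$. Then $z$ satisfies the elevator condition.
\end{lem}

\begin{proof}
Choose $Q=P_m(\xi)$ with closure disjoint from $\Lambda(\eta)$. The set $\omega(z)$ meets $\Lambda(\eta)$. So for each $\ell$, the orbit of $z$ has $\ell$ consecutive points outside $Q$. Let $t$ be the first time at which such a stretch begins, and let $u\ge t+\ell$ be the first time after $t$ with $f^u(z)\in Q$. Let $W_j\ni f^j(z)$ be the pullbacks of $Q=W_u$.

The pieces $W_t,\dots,W_{u-1}$ are pairwise disjoint and miss $Q$. The pieces $W_0,\dots,W_t$ are also pairwise disjoint. Indeed, if $W_i$ meets $W_j$ with $i<j\le t$, then $W_i\subset W_j$. So $f^{i+t-j}(z)\in W_t$, and a stretch begins before time $t$. Therefore $\deg(f^u:W_0\to Q)\le\delta_0^2$.

The points $f^u(z)$ might approach $\partial Q$ as $\ell\to\infty$, so we follow the orbit further. Take an open set $O\supset R$ such that $[y]\subset U$ for all $y\in\ol O\cap Y$. Let $v$ be the first time at least $u+m$ with $f^v(z)\in O$. Along a sequence $\ell\to\infty$, the points $f^v(z)$ converge to some $y\in\ol O\cap Y$. Choose $n\ge n_0$ so that $n$-small sets meeting $R$ lie in $O$. Let $D'\Subset D\subset U$ be $n$-small Jordan neighborhoods of $[y]$. Then $f^v([z])\subset D'$ for large $\ell$.

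Pull $D$ back along the orbit from time $v$. At times $j$ with $u+m\le j<v$, the pullback contains $f^j(z)\notin O$ and so misses $R$. The pullback at time $u+m$ lies in $U$. Hence the pullback at time $u$ lies in $Q$, and the one at time $0$ lies in $W_0$. By Lemma \ref{lem:count}, the total degree is at most $\delta_0^3d^m$.
\end{proof}

Call $z\in Y$ \emph{persistent} if $[z]$ is not eventually periodic and $z$ does not satisfy the elevator condition.

\begin{cor}\label{cor:min}
Let $z$ be persistent and $\Lambda=\Lambda(z)$. Then $\Lambda$ contains a recurrent critical fiber, $\Lambda(\eta)=\Lambda$ for every fiber $\eta\subset\Lambda$, and no fiber in $\Lambda$ is periodic.
\end{cor}

\begin{proof}
By Lemma \ref{lem:mane}, $\Lambda=\Lambda'$, so $\Lambda$ meets $R$. By Lemma \ref{lem:nonmin}, $\Lambda(\eta)\supset R\cap\Lambda$, and hence $\Lambda(\eta)\supset\Lambda'=\Lambda$. If $\eta$ were periodic, $\Lambda$ would be its cycle, and $z$ would land in it by Lemma \ref{lem:per}.
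\end{proof}

In particular, only finitely many sets $\Lambda$ arise from persistent points.

\section{On persistently recurrent critical fibers}\label{sec:rec}

We need only box mappings with finitely many branches. Such a map $F:\U\to\V$ is holomorphic, and $\U\subset\V\subset\C$ are finite unions of Jordan disks with disjoint closures. Each component of $\U$ is mapped properly onto a component of $\V$. Each component of $\V$ either is a component of $\U$ or compactly contains all components of $\U$ that it meets.

Let $K(F)$ be the non-escaping set and $PC$ the closure of the postcritical set. The \emph{$F$-pieces} of depth $n$ are the components of $F^{-n}(\V)$. Entry domains and \eqref{eq:entry} apply to them as before. The map $F$ is \emph{non-renormalizable} if no nest of pieces around a critical point is periodic. A piece $Q$ containing a critical point is a \emph{child} of $P$ if $F^k(Q)=P$ for some $k\ge1$ and $F^{k-1}$ is univalent on $F(Q)$. The map is \emph{persistently recurrent} if each critical orbit enters each critical piece infinitely often and each piece has finitely many children.

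Call $F$-pieces $A\Subset A^+$ a \emph{collared pair} if $A^+\sm A$ misses $PC$. The \emph{modulus} of the pair is $\md(A^+\sm\ol A)$. The following theorem of Kozlovski and van Strien rests on the enhanced nest of \cite{KSS} and the Covering Lemma of \cite{KL}; see also \cite{CDKS}.

\begin{thm}[Complex bounds, {\cite[Theorem 7.2]{KS}}]\label{th:bounds}
Let $F$ be a non-renormalizable, persistently recurrent box mapping whose periodic points are repelling, and let $c$ be a critical point. There are $m>0$ and collared pairs $(I_n,I_n^+)$ of modulus at least $m$, with $c\in I_n$, $\diam I_n\to0$ and $\Shape(I_n,c)\le1/m$.

The $I_n$ are terms of the enhanced nest, which is defined combinatorially. Thus, if $h$ conjugates $F$ to another such mapping, the pieces $h(I_n)$ have the same properties for large $n$, with suitable collars and a suitable $m$.
\end{thm}

The depth of $I_n^+$ tends to infinity. Indeed, any fixed piece around $c$ contains a point of $PC\sm\{c\}$, and this point is outside $I_n$ for large $n$.

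\begin{prop}\label{prop:box}
Let $z$ be persistent. There is a restriction $F$ of $f$, depending only on $\Lambda=\Lambda(z)$, that satisfies the hypotheses of Theorem \ref{th:bounds} and whose range has $N$-small components. Moreover $f^j([z])\subset K(F)$ for some $j$, and the orbit of $z$ enters every critical $F$-piece infinitely often.
\end{prop}

\begin{proof}
Take a fiber $\xi\subset R\cap\Lambda$ and a piece $W\supset\xi$ as in Lemma \ref{lem:strict}. Take $W$ so deep that its pullbacks meeting $\Lambda$ contain no critical point outside $\Lambda$. By Corollary \ref{cor:min}, every point of $\Lambda$ enters $W$. So the compact set $\Lambda$ is covered by finitely many disjoint entry domains $L_i$, each meeting $\Lambda$. Let $t_i$ be their entry times. Each $L_i$ is compactly contained in $W$ or disjoint from $W$. The map $f$ sends $L_i$ onto $W$ or onto some $L_k$ disjoint from $W$. The critical values of $f^{t_i}|_{L_i}$ lie in $\Lambda\cap W$.

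Choose a Jordan disk $W'\Subset W$ that compactly contains all $L_i\subset W$. It contains $\Lambda\cap W$. So the preimage $L_i'$ of $W'$ under $f^{t_i}|_{L_i}$ is a Jordan disk compactly contained in $L_i$. Put
\[
\U=\bigcup_iL_i',\qquad\V=W'\cup\U,\qquad F=f|_{\U}.
\]
In a coordinate with $\infty\in W\sm\ol{W'}$, this is a box mapping. Its critical points lie in $\Lambda$, and $\Lambda\subset K(F)$. Every orbit in $\U$ reaches $W'$ in bounded time. Hence all sufficiently deep $F$-pieces are compactly contained in $\V$, and $K(F)\cap P$ is compact for every $F$-piece $P$.

An $F$-piece of depth $n$ is $(N+n)$-small, so each nest of $F$-pieces shrinks into a fiber. No fiber in $\Lambda$ is periodic. Thus $F$ is non-renormalizable, and deep pieces along a periodic orbit contain no critical point. By the Schwarz lemma, periodic points are repelling.

Since $\U$ is a neighborhood of $\Lambda$, we have $f^j([z])\subset K(F)$ for some $j$. Each critical $F$-piece contains a fiber of $\Lambda$. It is therefore visited infinitely often by the orbit of $z$ and, by Corollary \ref{cor:min}, by every critical orbit of $F$.

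Finally, suppose that an $F$-piece $P$ has infinitely many children. Each is mapped onto $P$ with degree at most $d$. By \eqref{eq:entry}, the entry domains of $f^j(z)$ to these children are mapped onto $P$ with degree at most $d\delta_0$, at times tending to infinity. The images of $[z]$ at these times lie in the compact subset $K(F)\cap P$ of $P$. So $z$ satisfies the elevator condition, a contradiction.
\end{proof}

\begin{lem}\label{lem:collar}
Let $(A,A^+)$ be a collared pair of modulus at least $m$, and let the orbit of $x\in K(F)$ first enter $A$ at time $t\ge1$. Let $B\subset B^+$ be the pullbacks containing $x$. Then $F^t:B^+\to A^+$ has degree at most $\delta_0$, $B$ is the whole preimage of $A$ in $B^+$, and $(B,B^+)$ is a collared pair of modulus at least $m/\delta_0$.
\end{lem}

\begin{proof}
The critical values of $F^t|_{B^+}$ lie in $PC\cap A^+\subset A$, so the preimage of $A$ is connected. Now use \eqref{eq:entry}, the invariance of $PC$, and Lemma \ref{lem:dist}.
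\end{proof}

Let $z$ be persistent with $[z]\subset K(F)$. We write $(V_n,V_n^+)$ for the pullback of $(I_n,I_n^+)$ to $z$ given by this lemma. The $V_n^+$ shrink to $[z]\subset V_n$, and the moduli are bounded below. So $[z]=\{z\}$. Together with Lemma \ref{lem:per}, this gives the following.

\begin{cor}\label{cor:tri}
Every $z\in Y\sm\bigcup_{i,n}f^{-n}(\K_i)$ has $[z]=\{z\}$ and lies in $J$. Apart from countably many preperiodic points, each such $z$ satisfies the elevator condition or is persistent.
\end{cor}

\section{Proofs of Theorems \ref{th:A} and \ref{th:B}}\label{sec:proofs}

\begin{lem}\label{lem:erg}
Let $z$ satisfy the elevator condition.
\begin{enumerate}
\item If $z$ is a density point of a completely invariant measurable set $A\subset J$, then $A$ has full measure in $\hC$.
\item If an invariant line field $\mu$ on $J$ is almost continuous at $z$ with $|\mu(z)|=1$, then $f$ is a flexible Latt\`es map.
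\end{enumerate}
\end{lem}

\begin{proof}
Let $\varphi_k:(\D,0)\to(D_k,z)$ be conformal. The proper maps $f^{n_k}\circ\varphi_k:\D\to D$ have bounded degree and send $0$ into $D'$. Along a subsequence they converge to a non-constant map. So on some disk $O\subset D$ they have inverse branches $\chi_k$ converging to a univalent map $\chi$. We apply Lemma \ref{lem:blow}.

In (1), we have $\mathbf 1_A=\mathbf 1_A\circ\varphi_k\circ\chi_k$ on $O$, so $A$ has full measure in $O$. Then $O\subset J$, and an iterate of $O$ covers the sphere.

In (2), we have $\mu=\chi_k^*\varphi_k^*\mu$ on $O$. In the limit, $\mu$ is almost everywhere on $O$ the pullback of a constant line field by $\varphi\circ\chi$. So $O\subset J$, and $\mu$ is holomorphic on $O$. By \cite[Lemma 3.16]{Mc}, a rational map with an invariant line field that is holomorphic on a nonempty open subset of $J$ is a flexible Latt\`es map.
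\end{proof}

\subsection{Proof of Theorem \ref{th:A}}
Suppose that $f$ is not a flexible Latt\`es map and that $\mu$ is nonzero on a set of positive measure outside $\bigcup f^{-n}(\K_i)$. Choose in this set a point $z$ of almost continuity that is not preperiodic and whose orbit contains no critical point. By Corollary \ref{cor:tri} and Lemma \ref{lem:erg}, $z$ is persistent. Replacing it by an iterate, assume $z\in K(F)$.

As in \cite{Sh,RYZ}, we build branched maps between small neighborhoods of $z$ that preserve $\mu$. Let $v\ge0$ be least such that $B=F^v(V_n)$ contains a critical point $c'$. By Lemma \ref{lem:collar}, $F^v$ is univalent on $V_n^+$, and $(B,F^v(V_n^+))$ is a collared pair. Pull this pair back by the first return of $c'$ to $B$, obtaining a pair $(\Gamma,\Gamma^+)$ around $c'$. Pull that pair back by the first entry of $z$ to $\Gamma$, obtaining a pair $(Z_n,Z_n^+)$ around $z$. Composing the two forward maps with the inverse of $F^v|_{V_n^+}$ gives a proper map
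\[
h_n:(Z_n,Z_n^+)\to(V_n,V_n^+),\qquad h_n^*\mu=\mu .
\]
It has degree at most $\delta_0^2$, and a critical point in $Z_n$ at a preimage of $c'$. Both pairs have modulus at least $m/\delta_0^3$ and shrink to $z$.

Let $\varphi_n:(\D,0)\to(V_n^+,z)$ and $\psi_n:(\D,0)\to(Z_n^+,z)$ be conformal, and put $b_n=\varphi_n^{-1}\circ h_n\circ\psi_n$. By the bound on moduli, $b_n(0)$ and a critical point of $b_n$ stay in a compact subset of $\D$. Along a subsequence, $b_n$ tends to a non-constant Blaschke product $b$ with a critical point in $\D$. Let $\varphi,\psi$ be the limits given by Lemma \ref{lem:blow}. Passing to the limit in $b_n^*\varphi_n^*\mu=\psi_n^*\mu$ shows that the holomorphic function $(\varphi\circ b)'/\psi'$ is real. It is therefore constant, and it vanishes at the critical point. So $b$ is constant, a contradiction. \qed

\subsection{Proof of Theorem \ref{th:B}}
We first correct $h$ on the attracting basins. This step is standard (compare \cite{McS}), and we include the argument.

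\begin{lem}\label{lem:fatou}
There is a conjugacy from $f$ to $g$ that equals $h$ on $Y$ and is quasiconformal on $\hC\sm Y$.
\end{lem}

\begin{proof}
Let $a$ be an attracting point of period $p$, and $B$ the basin of its cycle. Mark the grand orbits of $a$ and of the critical points. On a small disk $T\ni a$ with $f^p(T)\subset T$, we construct an isotopy $h_t$ of conjugacies from $f^p$ to $g^p$. It satisfies $h_0=h$, equals $h$ at marked points, sends unmarked points to unmarked points, and ends at a quasiconformal map $h_1$.

If the multiplier is nonzero, $h$ descends to a homeomorphism of the quotient tori, which have finitely many marked points. Isotope it to a diffeomorphism relative to these points, and lift.

Otherwise, in B\"ottcher coordinates $h$ commutes with $w\mapsto w^k$ for some $k\ge2$. It then preserves the cyclically ordered point preimages of all iterates, so it commutes with rotations. In the coordinate $\log w=x+iy$ it has the form $u(x)+iy$, where $\operatorname{Re}u$ is increasing and $u(kx)-ku(x)$ is constant. Choose a discrete set of nodes $x$, invariant under multiplication by $k$, that includes the levels of all marked points. Let $u_1$ be the piecewise linear interpolation of $u$ at the nodes, and use $(1-t)u+tu_1$ to define $h_t$. The slope of $u_1$ takes finitely many values, all with positive real part. So $h_1$ is quasiconformal.

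For $x\in B$ with $f^n(x)\in T$, lift the path $t\mapsto h_t(f^n(x))$ by $g^n$, starting at $h(x)$. The path is constant or avoids the critical values, so the lift is unique. This extends $h_t$ to an isotopy of conjugacies $B\to h(B)$, and $h_1$ keeps its dilatation.

It remains to check continuity at $\partial B$. Let $T^*=\bigcup_{0\le j<p}f^j(T)$. The orbit of any $x\in B\sm T^*$ passes through the compact set $\ol{f^{-1}(T^*)}\sm T^*$. The paths $t\mapsto h_t(y)$ of points $y$ of this set are equicontinuous, and lie in a compact subset of $h(B)$ that misses the cycle. Cover that subset by finitely many round disks whose doubles lie in $h(B)$, miss the cycle, and contain no postcritical point except possibly the center. The pullbacks of the doubles are disks mapped with bounded degree. Hence the pullbacks of the disks have bounded hyperbolic diameter in $h(B)$. So the hyperbolic distance from $h(x)$ to $h_1(x)$ is bounded, and their spherical distance tends to zero as $x\to\partial B$. Thus $h_1$, extended by $h$, is a homeomorphism. Repeat this for each attracting cycle.
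\end{proof}

Denote the new conjugacy again by $h$. We use it to transport the gap, fibers, puzzles and box mappings of $f$ to $g$, and we verify the hypotheses of Lemma \ref{lem:qc}. Let
\[
X=(\hC\sm Y)\cup\bigcup_{i,n}f^{-n}(\K_i\cap Y).
\]
Let $H_i$ be a quasiconformal extension of $h|_{\K_i\cap Y}$. Near a non-critical point of $f^n$, the map $h$ agrees on $f^{-n}(\K_i\cap Y)$ with a branch of $g^{-n}\circ H_i\circ f^n$. So $X$ has the form required in Lemma \ref{lem:qc}, up to a countable set.

From now on we discard the preperiodic points and the grand orbits of the critical points, which form a countable set. Since $f$ and $g$ are locally conformal at the remaining points and their images, the Borel sets $G_M^*=\bigcap_{M'>M}G_{M'}$ are completely invariant. By Corollary \ref{cor:tri}, a point $z\notin X$ is of one of two types.

Suppose that $z$ is persistent and lies in $K(F)$. The disks $V_n$ and $h(V_n)$ are the entry domains of $z$ and $h(z)$ to $I_n$ and $h(I_n)$. By Theorem \ref{th:bounds} and Lemmas \ref{lem:collar} and \ref{lem:dist}, each has bounded shape about one of its points, with a bound independent of $z$ and $n$. Only finitely many maps $F$ occur. So by invariance there is $M_0$ such that all persistent points lie in $G_{M_0}^*$.

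Suppose that $z$ satisfies the elevator condition. By Lemma \ref{lem:dist}, the disks $D_k'$ and $h(D_k')$ have bounded shape about preimages of a fixed point of $D'$ and of $h(D')$, respectively. So $z\in G_M$ for some $M$ depending on $z$.

We still need a bound that is uniform almost everywhere. For each integer $M>M_0$, the set $A_M=G_M^*\sm(G_{M_0}^*\cup X)$ is completely invariant, lies in $J$, and consists of points satisfying the elevator condition. If all $A_M$ are null, then almost every point outside $X$ lies in $G_{M_0+1}$. Otherwise some $A_M$ has a density point, and so has full measure by Lemma \ref{lem:erg}(1). Then almost every point lies in $G_{M+1}$. In both cases Lemma \ref{lem:qc} shows that $h$ is quasiconformal. \qed

\subsection{Proof of Corollary \ref{cor:D}}
If $f$ is non-renormalizable then $s=0$, which gives (1) and the first case of (2).

In general, let $f$ carry an invariant line field and not be a flexible Latt\`es map. By Theorem \ref{th:A}, the line field is nonzero on a subset of positive measure of some $\partial\K_i$. Straightening \cite{DH} gives a polynomial with an invariant line field on its Julia set. By \cite[Theorem 1.1]{KS}, such a polynomial is infinitely renormalizable or has an indifferent cycle. This proves (2) and the first assertion of (3).

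Finally, structurally stable maps are dense in $\Rat_d$, and a structurally stable map that is not hyperbolic carries an invariant line field on $J$ \cite{McS}. Latt\`es maps are not structurally stable. Since $\G_d$ is open, the rest of (3) follows. \qed

\end{document}
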